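\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}

\begin{document}

\title{Regularity and Bernstein Property of Anisotropic Minimal Surfaces without Ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sets that minimize an anisotropic perimeter whose integrand is strictly convex but need not be elliptic. For every such integrand of class $C^{1,1}$, we prove that all minimizers in $\R^3$ have $C^1$ boundary and that all nontrivial entire minimizers are half-spaces. No graph, monotonicity or topological condition is imposed. Thus ellipticity can be removed from the three-dimensional theorem of Almgren, Schoen and Simon, with $C^1$ regularity as the conclusion. In $\R^n$, for $C^{1,\alpha}$ integrands with a modulus of convexity of power type, the boundary is a Lipschitz hypersurface outside a closed set of $\HH^{n-2-\alpha}$ measure zero. In particular, the $\ell^p$-minimal surfaces of $\R^3$ are $C^1$ for all $2\le p<\infty$.
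\end{abstract}

\section{Introduction}

In a crystal or a composite medium, the energy of an interface depends on its orientation. The usual model is the anisotropic perimeter $\int_{\partial^*E}\varphi(\nu)\,d\HH^{n-1}$, where $\nu$ is the outer normal of the set $E$ and $\varphi$ is convex and one-homogeneous \cite{T78}. Convexity yields the existence of minimizers. Their regularity has been studied mostly under the stronger condition of \emph{ellipticity}, which asks that the Hessian of $\varphi$ be uniformly positive in the directions tangent to the sphere.

The elliptic theory is classical. Jenkins \cite{J61} proved a Bernstein theorem for graphs in $\R^3$. Almgren, Schoen and Simon \cite{ASS77} showed that, for smooth elliptic integrands, the singular set of a minimizer has $\HH^{n-3}$ measure zero. In particular, it is empty in $\R^3$. Figalli \cite{F17} reduced the required smoothness to $C^{1,1}$ while keeping ellipticity. Everywhere regularity stops at dimension three, since Morgan \cite{M91} found a singular minimizing cone in $\R^4$.

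Many natural integrands are strictly convex without being elliptic. The simplest are the $\ell^p$ norms with $p>2$, which degenerate along all the coordinate great circles. For the corresponding problem on \emph{graphs} there is a substantial planar theory. De Silva and Savin \cite{DS10} proved that Lipschitz minimizers in two variables are $C^1$ for a large class of strictly convex integrands, which contains those of class $C^{1,1}$. See \cite{BB18} for orthotropic integrands, \cite{LT26} for recent progress, and \cite{Mo20} for higher dimensions. These results start from a function. A minimizing boundary, on the other hand, may a priori have folds and handles at all scales, and there is no monotonicity formula to control them. To our knowledge it has been open whether the theorem of Almgren, Schoen and Simon survives without ellipticity, even for the $\ell^4$ norm in $\R^3$.

The aim of this paper is to answer this question for all integrands of class $C^{1,1}$. We show that, within this class, strict convexity is necessary and sufficient for every minimizer in $\R^3$ to be $C^1$ (see Theorem \ref{T1} and Remark 2.1). We also classify all entire minimizers in $\R^3$ (see Theorem \ref{T2}). In higher dimensions we recover the bound $\HH^{n-3}(S)=0$ for the set $S$ where the boundary is not a Lipschitz graph, under a convexity condition that holds for every $\ell^p$ norm with $2\le p<\infty$ (see Theorem \ref{T3}).

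We emphasize what is not proved here. For strictly convex integrands that are not $C^{1,1}$, everywhere regularity in $\R^3$ is left open. For the $\ell^p$ norms with $1<p<2$ we obtain only $\HH^{2-p}(S)=0$, and integrands with corners are not covered.

Our approach never linearizes the equation. It relies on comparing $E$ with its translates. The main tool is an \emph{averaging principle} (Proposition \ref{avg}). We translate $E$ by all vectors of length less than $h$, cut off the translations near the boundary of the domain, and average the resulting indicator functions. The cut-off costs $O(h^{1+\alpha})$. The gain in Jensen's inequality is exactly the integral of a natural excess at scale $h$. In $\R^3$, with $\alpha=1$, it follows that the excesses of disjoint balls of equal radius have a small sum. Cut-off translations were used by Savin and Valdinoci \cite{SV13}, and by Cinti, Serra and Valdinoci \cite{CSV19}, to prove monotonicity and flatness. Here we average over a whole ball of translations, which turns their device into an estimate at every scale.

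Small excess at all scales does not by itself prevent the normal from drifting slowly from one scale to the next. We exclude this in two steps. First we find a cylinder on whose lateral boundary there is no drift, so that $E$ is ordered there with all its translates along a wide cone. Then we propagate this order into the cylinder, in the manner of the Hilbert--Haar gradient estimate (see \cite[Chapter 1]{G03}). In higher dimensions such a cylinder is not available. There we run a De Giorgi iteration on the opening of the cone. As in \cite{F17}, the excess is then measured with respect to a graph rather than a plane.

The paper proceeds as follows. Section \ref{s2} fixes the notation and states the results. Section \ref{s3} establishes the averaging principle and a lemma on cones. Section \ref{s4} describes the local structure of minimizers and proves the main theorems. The appendix contains a capacity estimate.

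\section{Notations and Main Results}\label{s2}

Let $n\ge3$. An \emph{integrand} is a convex, positively one-homogeneous function $\varphi:\R^n\to[0,\infty)$ with $\Lambda^{-1}\le\varphi\le\Lambda$ on the unit sphere, for some $\Lambda\geq1$. It need not be even. Its \emph{Wulff shape} is
$$W=\{\xi\in\R^n:\ \xi\cdot\nu\le\varphi(\nu)\text{ for all }\nu\}.$$
If $\varphi$ is differentiable at $\nu$, then $\nabla\varphi(\nu)\in W$ and $\nabla\varphi(\nu)\cdot\nu=\varphi(\nu)$.

For $f\in BV_{\rm loc}$ put $\Phi(f;A)=\int_A\varphi(-Df)$. For a set $E$ of locally finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\nu$, put
$$\Phi(E;A)=\Phi(1_E;A)=\int_{\partial^*E\cap A}\varphi(\nu).$$
All integrals over $\partial^*E$ are taken with respect to $\HH^{n-1}$. We call $E$ a \emph{minimizer} in an open set $\Omega$ if $\Phi(E;A)\le\Phi(F;A)$ whenever $A$ is open and $E\Delta F\Subset A\Subset\Omega$. The letters $c,C$ denote positive constants that depend only on $n$ and $\varphi$, unless stated otherwise.

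We use the following standard facts (see \cite{AFP00,Ma12}). They require only convexity and the bounds on $\varphi$.

\smallskip
\noindent\textbf{(P1)} For open $A$, the functional $\Phi(\cdot;A)$ is convex and lower semicontinuous in $L^1_{\rm loc}$, and it satisfies the coarea formula. Hence a minimizer $E$ also satisfies $\Phi(E;A)\le\Phi(f;A)$ for every $[0,1]$-valued $f\in BV_{\rm loc}$ that equals $1_E$ outside a compact subset of $A$.

\smallskip
\noindent\textbf{(P2)} $\Phi(E\cup F;A)+\Phi(E\cap F;A)\le\Phi(E;A)+\Phi(F;A)$.

\smallskip
\noindent\textbf{(P3)} A minimizer is a $\Lambda^2$-quasiminimizer of the usual perimeter, so it obeys the density estimates. After a change on a null set, which we always make, $E$ is open, $|\partial E\cap\Omega|=0$, and for $B_r(x)\subset\Omega$:
\begin{align*}
&|E\cap B_r(x)|\ge cr^n\ \text{ if }x\in\overline E,\qquad |B_r(x)\setminus E|\ge cr^n\ \text{ if }x\notin E,\\
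&\HH^{n-1}(\partial^*E\cap B_r(x))\le Cr^{n-1},\qquad \HH^{n-1}(\partial^*E\cap B_r(x))\ge cr^{n-1}\ \text{ if }x\in\partial E.
\end{align*}

We shall refer to the following hypotheses.

\smallskip
\noindent\textbf{(H1)} (Strict convexity) $\varphi(\nu+\tilde\nu)<\varphi(\nu)+\varphi(\tilde\nu)$ for distinct unit vectors $\nu,\tilde\nu$.

\smallskip
\noindent\textbf{(H2)} (Smoothness) $\varphi\in C^{1,\alpha}_{\rm loc}(\R^n\setminus\{0\})$ for some $\alpha\in(0,1]$.

\smallskip
\noindent\textbf{(H3)} (Power type) There is $q\ge2$ such that $\varphi(\nu)-\nabla\varphi(\tilde\nu)\cdot\nu\ge c|\nu-\tilde\nu|^q$ for all unit vectors $\nu,\tilde\nu$.

\smallskip
Ellipticity is the case $q=2$ of (H3), and (H3) implies (H1). Our main results are the following three theorems.

\begin{thm}\label{T1}
Let $n=3$, and assume \textnormal{(H1)} and \textnormal{(H2)} with $\alpha=1$. If $E$ is a minimizer in $\Omega$, then $\partial E\cap\Omega$ is an embedded $C^1$ surface. Moreover, there is a modulus of continuity $\omega$, depending only on $\varphi$, such that
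$$|\nu(x)-\nu(y)|\le\omega\Big(\frac{|x-y|}{{\rm dist}(x,\partial\Omega)}\Big)\qquad\text{for }x,y\in\partial E\cap\Omega.$$
\end{thm}

\begin{thm}\label{T2}
Let $n=3$, and assume \textnormal{(H2)} with $\alpha=1$. Then $E$ is a minimizer in $\R^3$ if and only if there is $\xi\in W$ with $\xi\cdot\nu=\varphi(\nu)$ almost everywhere on $\partial^*E$. If \textnormal{(H1)} also holds, the only minimizers in $\R^3$ are $\emptyset$, $\R^3$ and the half-spaces.
\end{thm}

\begin{thm}\label{T3}
Let $n\ge3$, assume \textnormal{(H2)--(H3)}, and let $E$ be a minimizer in $\Omega$. There is a relatively closed set $S\subset\partial E\cap\Omega$ with
$$\HH^{n-2-\alpha}(S)=0$$
such that $E$ is, after a rotation, the subgraph of a Lipschitz function near each point of $(\partial E\cap\Omega)\setminus S$. Moreover, at $\HH^{n-2-\alpha}$-almost every point of $\partial E\cap\Omega$, the boundary has a tangent plane and the normal is essentially continuous.
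\end{thm}

\noindent\textbf{Remark 2.1.} Strict convexity cannot be dropped from Theorem \ref{T1}. If it fails, then some $\xi\in W$ satisfies $\xi\cdot\nu=\varphi(\nu)$ for two independent unit vectors. A wedge with these two normals is a minimizer by Theorem \ref{T2}. The dimension cannot be raised in Theorems \ref{T1} and \ref{T2}, by \cite{M91}.

\begin{cor}
Let $\varphi(\nu)=(\sum_i|\nu_i|^p)^{1/p}$ with $1<p<\infty$. Then Theorem \ref{T3} holds with the exponent $n-1-\min\{p,2\}$. If $n=3$ and $p\ge2$, all minimizers have $C^1$ boundary, and all nontrivial entire minimizers are half-spaces.
\end{cor}

\begin{proof}
Hypothesis (H2) holds with $\alpha=\min\{p-1,1\}$. Let $q=\max\{p,2\}$. The modulus of convexity of $\ell^p$ has power type $q$ \cite{H56}. So $\varphi(a)=\varphi(b)=1$ implies
$$\nabla\varphi(b)\cdot\frac{a+b}2\le\varphi\Big(\frac{a+b}2\Big)\le1-c|a-b|^q.$$
Since $\nabla\varphi(b)\cdot b=1$, this gives (H3).
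\end{proof}

\section{Averaging Principle for Translates}\label{s3}

In this section $E$ is a minimizer in $\Omega$ and (H2) holds. For $B_r(x)\subset\Omega$, let $N(x,r)=\int_{\partial^*E\cap B_r(x)}\nu$ and define the \emph{excess}
$$e(x,r)=r^{1-n}\big[\Phi(E;B_r(x))-\varphi(N(x,r))\big].$$
It is invariant under translations and dilations. Since $\varphi$ is the support function of $W$,
\begin{equation}\label{exc}
e(x,r)=r^{1-n}\min_{\xi\in W}\int_{\partial^*E\cap B_r(x)}\big(\varphi(\nu)-\xi\cdot\nu\big).
\end{equation}
Let $\xi(x,r)$ attain this minimum. When $N(x,r)\ne0$ we take $\xi(x,r)=\nabla\varphi(N(x,r))$. By (P3), this is the case whenever $x\in\partial E$ and $e(x,r)$ is small. The integrand in \eqref{exc} is nonnegative, so
\begin{equation}\label{mono}
r^{n-1}e(x,r)\le s^{n-1}e(y,s)\qquad\text{if }B_r(x)\subset B_s(y).
\end{equation}

We begin with two consequences of (P2).

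\begin{lem}\label{lat}
Let $A\Subset\Omega$ be open.

{\rm(i)} Let $K\subset A$ be compact. The class of sets $F$ with $F\Delta E\subset K$ and $\Phi(F;A)=\Phi(E;A)$ is closed under countable unions and intersections.

{\rm(ii)} Let $U=\bigcap_{i\ge1}E_i$, where each $E_i$ is a minimizer in $\Omega$. If $U\subset F$ and $F\setminus U\Subset A$, then $\Phi(U;A)\le\Phi(F;A)$.
\end{lem}

\begin{proof}
(i) For two sets of the class, both terms on the left of (P2) are at least $\Phi(E;A)$. Hence both equal $\Phi(E;A)$. Lower semicontinuity extends this to countably many sets.

(ii) Let $F_0=F$ and $F_m=F_{m-1}\cap E_m$. Since $F_{m-1}\setminus E_m\Subset A$, we have $\Phi(F_{m-1}\cup E_m;A)\ge\Phi(E_m;A)$. By (P2), $\Phi(F_m;A)\le\Phi(F_{m-1};A)$. Now let $m\to\infty$.
\end{proof}

The next estimate is the basis of all three theorems.

\begin{prop}[Averaging Principle]\label{avg}
Let $\eta\in C_c^\infty(\Omega)$ be equal to $1$ on an open set $A$. Let $r\|\nabla\eta\|_\infty\le1/8$, and let $B_r(x_i)$ be disjoint balls with $B_{3r}(x_i)\subset A$. Then
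$$r^{n-2-\alpha}\sum_ie(x_i,r)\le C\int_{\partial^*E}|\nabla\eta|^{1+\alpha}.$$
\end{prop}

\begin{proof}
Put $h=2r$, and fix an open set $O$ with ${\rm supp}\,\eta\subset O\Subset\Omega$. For $|k|<h$, the map $T_k(x)=x+\eta(x)k$ is a diffeomorphism that equals the identity outside ${\rm supp}\,\eta$. Let $E_k=T_k(E)$. The cofactor matrix of $I+k\otimes\nabla\eta$ sends $\nu$ to $\nu+\tau_k$, where
$$\tau_k=(k\cdot\nabla\eta)\nu-(k\cdot\nu)\nabla\eta.$$
The area formula therefore gives $\Phi(E_k;O)=\int_{\partial^*E\cap O}\varphi(\nu+\tau_k)$. Note that $\tau_{-k}=-\tau_k$ and $|\tau_k|\le2h|\nabla\eta|\le1/2$. Write $\langle\cdot\rangle$ for the average over $k\in B_h(0)$. By (H2), the first-order terms cancel in the average, and
\begin{equation}\label{cost}
\langle\Phi(E_k;O)\rangle\le\Phi(E;O)+Ch^{1+\alpha}\int_{\partial^*E}|\nabla\eta|^{1+\alpha}.
\end{equation}

Let $f=\langle1_{E_k}\rangle$. By (P1), $\Phi(f;O)\ge\Phi(E;O)$. By convexity, the measure
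$$\mu=\langle\Phi(E_k;\cdot)\rangle-\Phi(f;\cdot)$$
is nonnegative. Hence $\mu(O)$ is at most the last term of \eqref{cost}.

On the open set $A_h=\{y:\overline{B_h(y)}\subset A\}$ we have $E_k=E+k$. So on $A_h$ the measures $\langle\Phi(E_k;\cdot)\rangle$ and $-Df$ have the densities $|B_h|^{-1}\Phi(E;B_h(y))$ and $|B_h|^{-1}N(y,h)$, respectively. Thus $\mu$ has density $|B_h|^{-1}h^{n-1}e(y,h)$ there, and we obtain
$$\int_{A_h}e(y,h)\,dy\le Ch^{2+\alpha}\int_{\partial^*E}|\nabla\eta|^{1+\alpha}.$$
Finally, $B_r(x_i)\subset A_h$, and \eqref{mono} gives $e(x_i,r)\le2^{n-1}e(y,h)$ for $y\in B_r(x_i)$. Integrating over these balls completes the proof.
\end{proof}

In dimension three the right-hand side can be made small.

\begin{prop}\label{log}
Let $n=3$ and $\alpha=1$. Let $E$ be a minimizer in $B_R(0)$, with $R$ large. If the balls $B_r(x_i)$ are disjoint, $r\le20$ and $|x_i|\le3$, then
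$$\sum_ie(x_i,r)\le\frac C{\log R}.$$
\end{prop}

\begin{proof}
Choose $\eta\in C_c^\infty(B_{R/2}(0))$ with $\eta=1$ on $B_{100}(0)$ and $|\nabla\eta(x)|\le C/(|x|\log R)$. By (P3), each dyadic annulus contributes at most $C/\log^2R$ to $\int_{\partial^*E}|\nabla\eta|^2$. Apply Proposition \ref{avg}.
\end{proof}

The last lemma of this section converts integral information on the normal into an order relation between points.

\begin{lem}[Cone Lemma]\label{cone}
Let $x\in\overline E$, $y\notin E$ and $r=|y-x|>0$, with $B_{2r}(x)\subset\Omega$. For every $\delta\in(0,1)$,
$$\HH^{n-1}\big(\{z\in\partial^*E\cap B_{2r}(x):\ \nu(z)\cdot(y-x)>-\delta r\}\big)\ge c\,\delta^nr^{n-1}.$$
\end{lem}

\begin{proof}
Let $b$ denote the left-hand side and let $s=\delta r/2$. By (P3), the sets $X=E\cap B_s(x)$ and $Y=B_s(y)\setminus E$ have measure at least $cs^n$. Both are compactly contained in the convex set $B_{2r}(x)$. Mollifying $1_E$ and integrating along segments gives
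$$|X\cap(Y-k)|\le\int_{\partial^*E\cap B_{2r}(x)}(\nu\cdot k)_+\qquad\text{for all }k\in\R^n.$$
The left side vanishes unless $|k-(y-x)|<\delta r$. For such $k$, we have $|k|\le2r$, and $\nu\cdot k>0$ implies $\nu\cdot(y-x)>-\delta r$. So the right side is at most $2rb$. Integrating in $k$ yields $|X||Y|\le Cs^nrb$, which is the claim.
\end{proof}

\section{Geometric Structure of Minimizers}\label{s4}

Write $x=(x',x_n)$, and define the cylinders and cones
$$C_\rho=\{|x'|<\rho,\ |x_n|<1\},\qquad\KK_\ell=\{k:\ k_n\le-\ell|k'|\}.$$
We say that $E$ is \emph{$\ell$-graphical} if, in suitable orthonormal coordinates, $E\cap C_1=\{x_n<u(x')\}\cap C_1$ for an $\ell$-Lipschitz function $u$. The main theorems rest on two local statements.

\begin{thm}\label{L1}
Let $n=3$, and assume \textnormal{(H1)} and \textnormal{(H2)} with $\alpha=1$. For every $\ell\in(0,1/8]$ there is $R$ such that every minimizer $E$ in $B_R(0)$ with $0\in\partial E$ is $\ell$-graphical.
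\end{thm}

\begin{thm}\label{L2}
Let $n\ge3$, and assume \textnormal{(H2)--(H3)}. For every $\ell\in(0,1]$ there is $\varepsilon_\ell>0$ such that every minimizer $E$ in $B_{20}(0)$ with $0\in\partial E$ and $e(0,20)\le\varepsilon_\ell$ is $\ell$-graphical.
\end{thm}

We prove these in Subsections \ref{ss1} and \ref{ss2}, and deduce the main theorems in Subsection \ref{ss3}.

\subsection{Proof of Theorem \ref{L1}.}\label{ss1}

No quantitative convexity is assumed, so we measure oscillations through the field $\zeta=\nabla\varphi(\nu)$ rather than through $\nu$.

\begin{lem}\label{zeta}
If $\alpha=1$, then $\displaystyle\int_{\partial^*E\cap B_r(x)}|\zeta-\xi(x,r)|^2\le Cr^{n-1}e(x,r)$.
\end{lem}

\begin{proof}
For $\xi\in W$, $|\nu|=1$ and $|\tau|\le1/2$, hypothesis (H2) gives
$$0\le\varphi(\nu+\tau)-\xi\cdot(\nu+\tau)\le\varphi(\nu)-\xi\cdot\nu+(\zeta-\xi)\cdot\tau+C|\tau|^2.$$
Since $|\zeta-\xi|\le2\Lambda$, we may take $\tau=-c(\zeta-\xi)$ with $c$ small. This shows that $\varphi(\nu)-\xi\cdot\nu\ge c|\zeta-\xi|^2$. Now use \eqref{exc}.
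\end{proof}

\begin{proof}[Proof of Theorem \ref{L1}]
Let $\varepsilon=C/\log R$ be the bound in Proposition \ref{log}. It is as small as we wish. In particular $e(0,20)\le\varepsilon$, so $N(0,20)\neq0$. Choose coordinates in which $N(0,20)$ points along $e_3$, and let $\xi_0=\xi(0,20)=\nabla\varphi(e_3)$.

Call $(x,y)$ a \emph{bad pair} if $x\in\overline E$, $y\notin E$ and $y-x\in\KK_\ell\setminus\{0\}$. For such a pair, let $r=|y-x|$. Then $e_3\cdot(y-x)\le-\ell r/2$. Hence $\nu\cdot(y-x)>-\ell r/4$ forces $|\nu-e_3|\ge\ell/4$. By (H1), the continuous map $\nabla\varphi$ is injective on the unit sphere. So Lemma \ref{cone} provides $\kappa>0$, depending only on $\varphi$ and $\ell$, such that
\begin{equation}\label{bad}
\int_{\partial^*E\cap B_{2r}(x)}|\zeta-\xi_0|^2\ge\kappa r^2\qquad\text{for every bad pair in }B_3(0).
\end{equation}

\smallskip
\emph{Step 1: long pairs.} By Lemma \ref{zeta}, the integral in \eqref{bad} is at most $C\varepsilon$. So, for small $\varepsilon$, there is no bad pair in $B_3(0)$ with $r\ge1/4$. Apply this to the pairs $(0,y)$ and $(x,0)$, recalling that $\ell\le1/8$. We find that, within $\overline{C_2}\subset B_3(0)$,
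\begin{equation}\label{slab}
\{x_3\le-1/4\}\subset E,\qquad\{x_3\ge1/4\}\cap\overline E=\emptyset.
\end{equation}

\smallskip
\emph{Step 2: a good cylinder.} We claim that there is $\rho\in(1,2)$ such that no bad pair in $\overline{C_2}$ has one of its points on $\Gamma=\{|x'|=\rho\}$.

Let $r_j=2^{-j}$ for $j\ge0$, and let
$$G_j=\{z\in\partial E\cap B_3(0):\ e(z,4r_j)>\sqrt\varepsilon\,2^{-j/2}\}.$$
By Proposition \ref{log}, a family of disjoint balls of radius $4r_j$ centered in $G_j$ has at most $\sqrt\varepsilon\,2^{j/2}$ members. So that many balls of radius $8r_j$ cover $G_j$. Consequently, the set of those $\rho$ for which $\big||z'|-\rho\big|\le r_j$ for some $j$ and some $z\in G_j$ has measure at most
$$\sum_{j\ge0}18r_j\sqrt\varepsilon\,2^{j/2}\le C\sqrt\varepsilon<1.$$
Fix $\rho\in(1,2)$ outside this set.

Let $z\in\partial E\cap B_3(0)$ satisfy $\big||z'|-\rho\big|\le r_j$. Then $z\notin G_i$ for all $i\le j$. By Lemma \ref{zeta} and the lower area bound in (P3),
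$$|\xi(z,4)-\xi_0|\le C\varepsilon^{1/4},\qquad|\xi(z,4r_{i+1})-\xi(z,4r_i)|\le C\varepsilon^{1/4}2^{-i/4}\quad(i<j).$$
These bounds are summable. Using Lemma \ref{zeta} once more, we get
\begin{equation}\label{nodrift}
\int_{\partial^*E\cap B_{4r_j}(z)}|\zeta-\xi_0|^2\le C\sqrt\varepsilon\,r_j^2.
\end{equation}

Suppose now that $(x,y)$ is a bad pair in $\overline{C_2}$ with a point on $\Gamma$. By Step 1, $r<1/4$. Choose $j$ with $r_j/2<r\le r_j$. The segment from $x$ to $y$ contains a point $z\in\partial E$. This point is within $r_j$ of $\Gamma$, and $B_{2r}(x)\subset B_{4r_j}(z)$. For small $\varepsilon$, \eqref{nodrift} contradicts \eqref{bad}. This proves the claim.

\smallskip
\emph{Step 3: propagation of the order.} Let $D=C_\rho$. Let $\mathcal M$ be the class of sets $F$ with $F\Delta E\subset\overline D$ and $\Phi(F;B_4(0))=\Phi(E;B_4(0))$. For $k\in\KK_\ell\setminus\{0\}$, put
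$$O_k=D\cap(D+k),\qquad V_k=O_k\cap(E+k)\setminus E.$$
If $y\in\overline{V_k}$, then $(y-k,y)$ is a bad pair in $\overline D$. By Step 2, neither of its points lies on $\Gamma$. By \eqref{slab}, $-1/4<y_3<y_3-k_3<1/4$. Hence $V_k\Subset O_k$.

Therefore, in $O_k$, the union $E\cup(E+k)$ is a competitor for $E$, and the intersection $E\cap(E+k)$ is a competitor for the minimizer $E+k$. By (P2), both comparisons are equalities. In other words, $E\cup V_k$ and $E\setminus(V_k-k)$ belong to $\mathcal M$. Let $k$ run over the nonzero rational points of $\KK_\ell$. By Lemma \ref{lat}(i), $\mathcal M$ contains
$$F^+=E\cup\bigcup_kV_k\qquad\text{and}\qquad F^-=E\setminus\bigcup_k(V_k-k).$$
Up to null sets, $F^\pm\cap D=\{x_3<u^\pm(x')\}\cap D$, where
$$u^+(x')=\sup_{y\in D\cap E}\big(y_3-\ell|x'-y'|\big),\qquad u^-(x')=\inf_{y\in D\setminus E}\big(y_3+\ell|x'-y'|\big).$$
Here rational $k$ suffice because $E$ is open and, by (P3), $D\setminus E$ lies in the closure of its interior. Both functions are $\ell$-Lipschitz, and $-1/4\le u^-\le u^+\le1/4$ for $|x'|\le\rho$.

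We next show that $u^-=u^+$ when $|x'|=\rho$. Otherwise there is $z\in\Gamma$ with $u^-(z')<z_3<u^+(z')$. Then there are $x\in D\cap E$ and $y\in D\setminus E$ such that $z-x$ and $y-z$ lie in the interior of $\KK_\ell$. If $z\in E$, then $(z,y)$ is a bad pair. If $z\notin E$, then $(x,z)$ is a bad pair. Both contradict Step 2.

Thus the subgraphs of $u^-$, $u^+$ and $(u^-+u^+)/2$ have the same trace on $\partial D$. Since $F^\pm\in\mathcal M$, the functions $u^\pm$ both minimize
$$\int_{|x'|<\rho}\varphi(-\nabla u,1)\,dx'$$
among these three. By (H1), the function $p\mapsto\varphi(-p,1)$ is strictly convex. It follows that $\nabla u^-=\nabla u^+$ almost everywhere, so $u^-=u^+$. As $F^-\subset E\subset F^+$ and $C_1\subset D$, the set $E$ is $\ell$-graphical.
\end{proof}

\subsection{Proof of Theorem \ref{L2}.}\label{ss2}

Choose coordinates in which $N(0,20)$ points along $e_n$. By \eqref{exc} and (H3),
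$$\int_{\partial^*E\cap B_{20}(0)}|\nu-e_n|^q\le C\varepsilon_\ell.$$
Let $\tau\in(0,\ell/24]$ be a constant to be chosen later. Apply Lemma \ref{cone} with $\delta=\tau/10$ to the pairs $(0,y)$ and $(x,0)$. If $\varepsilon_\ell$ is small in terms of $\tau$, we obtain
\begin{equation}\label{flat}
\{x_n\le-\tau\}\subset E\subset\{x_n<\tau\}\qquad\text{within }B_5(0).
\end{equation}

For $t\in[\ell/2,\ell]$, define
$$u_t(x')=\inf_{y\in C_3\setminus E}\big(y_n+t|x'-y'|\big),\qquad U_t=\{x_n<u_t(x')\}.$$
The function $u_t$ is $t$-Lipschitz and nondecreasing in $t$. In $C_3$ we have $|u_t|\le\tau$ and $U_t\subset E$. If $x\in C_2\cap E\setminus U_t$, the infimum is attained, and \eqref{flat} shows that
\begin{equation}\label{pair}
\text{there is }y\in C_3\setminus E\text{ with }y-x\in\KK_t\text{ and }0<|y-x|\le1/4.
\end{equation}
It follows that in $C_2$, up to a null set, $U_t$ is the intersection of the minimizers $E-k$ over the rational $k\in\KK_t$ with $|k|<1/2$.

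Let $\mathcal N_t$ be the set of unit vectors $\nu$ with $|\nu'|\le t\nu_n$. It contains the normals of $U_t$.

\begin{lem}\label{cacc}
Let $\eta=\eta(x')$ be smooth, with $0\le\eta\le1$ and with compact support in $\{|x'|<2\}$. Then
$$\int_{\partial^*E\cap C_2}\eta\,{\rm dist}(\nu,\mathcal N_t)^q\le C\int_{C_2\cap E\setminus U_t}|\nabla\eta|\,dx.$$
\end{lem}

\begin{proof}
Write $U=U_t$ and $a=(-\nabla u_t,1)$, and let $I$ be the integral on the right. Comparing $E$ with $(1-\eta)1_E+\eta1_U$ by (P1) gives
\begin{equation}\label{c1}
\int_{\partial^*E\cap C_2}\eta\,\varphi(\nu)\le\int\eta\,\varphi(a)\,dx'+\Lambda I.
\end{equation}

Let $\xi=\nabla\varphi(a)$, regarded as a vector field independent of $x_n$. By Lemma \ref{lat}(ii), the energy does not decrease when $u_t$ is replaced by $u_t+s\psi$, where $\psi\ge0$ is a test function and $s>0$ is small. Differentiating at $s=0$ shows that ${\rm div}\,\xi\ge0$ in the sense of distributions.

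Let $\xi^\delta$ be a mollification of $\xi$ in $x'$. It takes values in $W$ and has nonnegative divergence on the support of $\eta$. The divergence theorem gives
\begin{equation}\label{c2}
\int_{\partial^*E\cap C_2}\eta\,\xi^\delta\cdot\nu-\int\eta\,\xi^\delta\cdot a\,dx'=\int_{C_2\cap E\setminus U}{\rm div}(\eta\xi^\delta)\,dx\ge-\Lambda I.
\end{equation}
Subtracting \eqref{c2} from \eqref{c1}, we get
$$\int_{\partial^*E\cap C_2}\eta\,\big(\varphi(\nu)-\xi^\delta\cdot\nu\big)\le\int\eta\,(\xi-\xi^\delta)\cdot a\,dx'+2\Lambda I.$$
The first term on the right tends to $0$ with $\delta$. Each value of $\xi^\delta$ is an average of vectors $\nabla\varphi(\tilde\nu)$ with $\tilde\nu\in\mathcal N_t$. So (H3) gives $\varphi(\nu)-\xi^\delta\cdot\nu\ge c\,{\rm dist}(\nu,\mathcal N_t)^q$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
For $j\ge0$, let
$$\rho_j=1+2^{-j},\qquad t_j=\ell(1-2^{-j-1}),\qquad\Delta_j=t_{j+1}-t_j=\ell\,2^{-j-2},$$
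and let $m_j=|C_{\rho_j}\cap E\setminus U_{t_j}|$. By \eqref{flat}, $m_0\le C\tau$. We shall show that $m_j\to0$.

Let $x\in C_{\rho_{j+1}}\cap E\setminus U_{t_{j+1}}$. Take $y$ as in \eqref{pair} with $t=t_{j+1}$, and put $k=y-x$ and $r=|k|$. Since $k\in\KK_{t_{j+1}}$ and $t_{j+1}\le1$,
$$k_n+t_j|k'|\le\frac{\Delta_j}{t_{j+1}}\,k_n\le-\frac{\Delta_jr}{\sqrt2}.$$
This inequality has two consequences.

First, $y-z\in\KK_{t_j}$ for every $z$ in the ball $B_{\Delta_jr/4}(x)$. So this ball, which lies in $C_{\rho_j}$, does not meet $U_{t_j}$. By (P3), $m_j\ge c(\Delta_jr)^n$. Hence $2r\le2^{-j-2}$, provided that
\begin{equation}\label{side}
m_j\le c_0(\Delta_j2^{-j})^n
\end{equation}
for a suitable constant $c_0>0$.

Second, $\nu\cdot k\le-\Delta_jr/2$ for every $\nu\in\mathcal N_{t_j}$. So Lemma \ref{cone}, with $\delta=\Delta_j/4$, gives
\begin{equation}\label{low}
\int_{\partial^*E\cap B_{2r}(x)}{\rm dist}(\nu,\mathcal N_{t_j})^q\ge c\,\Delta_j^{n+q}r^{n-1}.
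\end{equation}

Assume \eqref{side}. Choose $\eta$ equal to $1$ for $|x'|\le\rho_{j+1}+2^{-j-2}$, supported in $\{|x'|<\rho_j\}$, with $|\nabla\eta|\le C2^j$. Then $\eta=1$ on all the balls $B_{2r}(x)$ above. By Vitali's lemma, there is a disjoint subfamily $B_{2r_i}(x_i)$ whose fivefold enlargements cover $C_{\rho_{j+1}}\cap E\setminus U_{t_{j+1}}$. From \eqref{low} and Lemma \ref{cacc},
$$m_{j+1}\le C\sum_ir_i^n\le C\Big(\sum_ir_i^{n-1}\Big)^{\frac n{n-1}}\le C\big(\Delta_j^{-n-q}2^jm_j\big)^{\frac n{n-1}}\le M^{j+1}m_j^{1+\frac1{n-1}},$$
where $M\ge1$ depends only on $n$, $\varphi$ and $\ell$.

Let $b=\max\{M^{n-1},4^n\}$. Choose $\tau$ so small that $m_0\le(Mb)^{1-n}$ and $m_0\le c_0(\ell/4)^n$. By induction, \eqref{side} holds and $m_j\le m_0b^{-j}$ for every $j$. Since $U_{t_j}\subset U_\ell\subset E$ in $C_1$, we conclude that $|C_1\cap E\setminus U_\ell|=0$. Thus $E$ is $\ell$-graphical.
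\end{proof}

\subsection{Proofs of the Main Theorems.}\label{ss3}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $x\in\partial E\cap\Omega$ and $B_d(x)\subset\Omega$. For $\ell\le1/8$, rescale Theorem \ref{L1}. It shows that $E$ is the subgraph of an $\ell$-Lipschitz function in $B_{d/R}(x)$, where $R$ depends only on $\ell$ and $\varphi$. So the essential oscillation of $\nu$ in that ball is at most $2\ell$. Since $\ell$ is arbitrary, $\nu$ has a continuous representative with the stated modulus. A Lipschitz graph with continuous normal is $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $E$ be a minimizer in $\R^3$. Rescaling Proposition \ref{log} and letting $R\to\infty$ gives $e(0,r)=0$ for every $r$. By \eqref{exc}, $\xi(0,r)\cdot\nu=\varphi(\nu)$ almost everywhere on $\partial^*E\cap B_r(0)$. Any limit point $\xi$ of $\xi(0,r)$ as $r\to\infty$ has the required property.

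Conversely, suppose that such a $\xi$ exists and that $E\Delta F\Subset A$. The divergence theorem gives
$$\Phi(F;A)\ge\int_{\partial^*F\cap A}\xi\cdot\nu_F=\int_{\partial^*E\cap A}\xi\cdot\nu=\Phi(E;A).$$

Under (H1), at most one unit vector satisfies $\xi\cdot\nu=\varphi(\nu)$. So the normal of $E$ is constant, and $E$ is $\emptyset$, $\R^3$ or a half-space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $s=n-2-\alpha$. For $\ell\in(0,1]$, let $S_\ell$ be the set of points of $\partial E\cap\Omega$ near which $E$ is not, in any orthonormal coordinates, the subgraph of an $\ell$-Lipschitz function. This set is relatively closed. By Theorem \ref{L2}, $e(x,r)>\varepsilon_\ell$ whenever $x\in S_\ell$ and $B_r(x)\subset\Omega$.

Let $K\subset S_\ell$ be compact, and let $\eta\in C_c^\infty(\Omega)$ equal $1$ near $K$. For small $r$, take a maximal family of disjoint balls of radius $r$ centered in $K$. The doubled balls cover $K$, and Proposition \ref{avg} bounds their number. Letting $r\to0$, we obtain
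$$\HH^s(K)\le\frac C{\varepsilon_\ell}\int_{\partial^*E}|\nabla\eta|^{1+\alpha}.$$
In particular $\HH^s(K)<\infty$. By Proposition A.1, the right-hand side can then be made arbitrarily small. Hence $\HH^s(S_\ell)=0$ for every $\ell$.

The first assertion holds with $S=S_1$. The second holds at every point of $\partial E\cap\Omega$ outside $\bigcup_{m\ge1}S_{1/m}$.
\end{proof}

\section*{Appendix}

Here we show that a set of finite $\HH^{n-2-\alpha}$ measure has zero capacity relative to a minimizing boundary. The argument is the classical one (compare \cite[Section 4.7]{EG92}).

\medskip
\noindent\textbf{Proposition A.1.} \emph{Let $E$ be a minimizer in $\Omega$, let $0<\alpha\le1$, and put $s=n-2-\alpha$. Let $K\subset\Omega$ be compact with $\HH^s(K)<\infty$. Then}
$$\inf\Big\{\int_{\partial^*E}|\nabla\eta|^{1+\alpha}:\ \eta\in C_c^\infty(\Omega),\ \eta=1\text{ near }K\Big\}=0.$$

\begin{proof}
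Let $V$ be open with $K\subset V\subset\Omega$. Cover $K$ by finitely many balls $B_{r_i}(x_i)$ such that $B_{4r_i}(x_i)\subset V$ and $\sum_ir_i^s\le M$, where $M=C(\HH^s(K)+1)$. Mollify the function
$$\max_i\ \min\{1,(2-|x-x_i|/r_i)_+\}$$
at a sufficiently small scale. This produces $\eta\in C_c^\infty(V)$, equal to $1$ near $K$, with $|\nabla\eta|\le\max_ir_i^{-1}1_{B_{3r_i}(x_i)}$. By (P3),
$$\int_{\partial^*E}|\nabla\eta|^{1+\alpha}\le C\sum_ir_i^{s}\le CM.$$

Repeat the construction to obtain $\eta_1,\dots,\eta_J$, where $\eta_{j+1}$ is supported in the interior of $\{\eta_j=1\}$. At each point, at most one of the gradients $\nabla\eta_j$ is nonzero. So the average $\eta=J^{-1}\sum_j\eta_j$ equals $1$ near $K$ and satisfies
$$\int_{\partial^*E}|\nabla\eta|^{1+\alpha}\le CMJ^{-\alpha}.$$
Let $J\to\infty$.
\end{proof}

\end{document}
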